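\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\rm(\arabic*)}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Sal}{\mathrm{Sal}}
\newcommand{\inv}{^{-1}}
\newcommand{\nov}[1]{(\!({#1})\!)}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Finite domination and virtual fibring]
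{Finite domination and aspherical manifolds that do not virtually fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  For every $n \geq 5$ we construct a closed aspherical smooth
  $n$-manifold with RFRS fundamental group whose $L^{2}$-\textsc{Betti}
  numbers vanish over every field, and no finite cover of which fibres
  over the circle. This disproves a conjecture of \textsc{Kielak}. For
  $n \geq 6$ the manifold even has trivial integral \textsc{Novikov}
  homology. We also exhibit RFRS groups which fibre algebraically over
  every field, but not virtually over the integers.
\end{abstract}

\keywords{Finite domination, \textsc{Novikov} homology, non-commutative
  localisation, virtual fibring, RFRS group, right-angled
  \textsc{Coxeter} group.}

\subjclass[2020]{57R22, 20J05, 20F55, 55U15, 16S85}

\maketitle

\tableofcontents

\part*{Introduction.}

\subsection*{Finite domination and fibring}

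Let $G$ be a group with a finite classifying space, and let
$\chi \colon G \to \bZ$ be an epimorphism with kernel~$K$. For a
commutative ring~$k$, the group ring $R = kG$ is strongly $\bZ$-graded
by~$\chi$, with $R_{0} = kK$. The group $K$ is of type $\FP(k)$
precisely when the chain complex of the universal cover is
\textit{$R_{0}$-finitely dominated}, that is, homotopy equivalent
over~$R_{0}$ to a bounded complex of finitely generated projective
modules. Finite domination can be tested after a change of rings, by
\textsc{Novikov} homology (\textsc{Ranicki}~\cite{Ran},
\textsc{H\"uttemann} and \textsc{Steers}~\cite{HS}) or, for complexes
over the non-negative part of~$R$, by a non-commutative localisation
(\textsc{H\"uttemann}~\cite{Hue}).

The geometric purpose of such tests is to decide whether a manifold
fibres over the circle. If $G$ is the fundamental group of a closed
aspherical manifold~$M$, each of the following statements implies the
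next:
\begin{itemize}
\item[(a)] $\chi$ is induced by a fibre bundle $M \to S^{1}$;
\item[(b)] $K$ is of type $\FP(\bZ)$;
\item[(c)] $K$ is of type $\FP(\bK)$ for every field~$\bK$.
\end{itemize}

\subsection*{Virtual fibring}

Now allow passage to finite covers, and suppose that $G$ is RFRS
(residually finite rationally solvable) in the sense of
\textsc{Agol}~\cite{Ago}. Then $G$ has $L^{2}$-\textsc{Betti} numbers
$\beta^{(2)}_{i}(G;\bK)$ over every field~$\bK$. By theorems of
\textsc{Kielak}~\cite{Kie1} and \textsc{Fisher}~\cite{Fis}, these
vanish for $i \leq d$ if and only if a subgroup of finite index maps
onto~$\bZ$ with kernel of type $\FP_{d}(\bK)$. Positive characteristic
cannot be ignored: \textsc{Avramidi}, \textsc{Okun} and
\textsc{Schreve}~\cite{AOS1} used it to show that certain closed
aspherical $7$-manifolds do not virtually fibre. \textsc{Fisher},
\textsc{Italiano} and \textsc{Kielak}~\cite{FIK} proved that an RFRS
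\textsc{Poincar\'e} duality group whose $L^{2}$-\textsc{Betti} numbers
vanish over all fields virtually satisfies~(c). The steps to~(b)
and~(a) are the subject of two conjectures in \textsc{Kielak}'s
survey~\cite{Kie2}:

\begin{conjecture*}
  Let $G$ be an RFRS group with $\beta^{(2)}_{i}(G;\bK) = 0$ for
  all~$i$ and all fields~$\bK$.
  \begin{itemize}
  \item[{\rm(I)}] If $G$ is a \textsc{Poincar\'e} duality group of
    dimension~$n$, then $G$ is virtually $K \rtimes \bZ$ with $K$ a
    \textsc{Poincar\'e} duality group of dimension~$n-1$.
  \item[{\rm(II)}] If $G$ is the fundamental group of a closed
    aspherical manifold~$M$, then $M$ virtually fibres over the circle.
  \end{itemize}
\end{conjecture*}

In dimension~$3$, statement~(II) is \textsc{Agol}'s fibring
theorem~\cite{Ago}.

\subsection*{Content of the paper}

We show that (II) is false in every dimension $n \geq 5$.

\begin{theoremA}
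  For every $n \geq 5$ there is a closed aspherical smooth
  $n$-manifold~$M$ such that $G = \pi_{1}(M)$ is an RFRS subgroup of a
  right-angled \textsc{Artin} group, and such that:
  \begin{enumerate}
  \item $\beta^{(2)}_{i}(G;\bK) = 0$ for all~$i$ and all fields~$\bK$.
  \item No subgroup of finite index in~$G$ maps onto~$\bZ$ with
    finitely presented kernel. In particular, no finite cover of~$M$
    fibres over the circle.
  \item If $n \geq 6$, there is an epimorphism $G \to \bZ$ whose kernel
    is of type $\FP(\bZ)$, and is a \textsc{Poincar\'e} duality group
    of dimension~$n-1$.
  \end{enumerate}
\end{theoremA}

Thus (b) does not imply~(a), even virtually, and (II) cannot be repaired
by assuming that integral \textsc{Novikov} homology vanishes. Our second
result shows that (c) does not virtually imply~(b) for RFRS groups in
general. So the \textsc{Kielak}--\textsc{Fisher} theorem does not extend
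to integer coefficients by combining all fields, and a proof of~(I) must
use duality.

\begin{theoremB}
  For every $d \geq 2$ there is an RFRS subgroup~$G$ of a right-angled
  \textsc{Artin} group, with a finite classifying space of
  dimension~$d+1$, such that:
  \begin{enumerate}
  \item There is an epimorphism $G \to \bZ$ whose kernel is of type
    $\FP(\bK)$ for every field~$\bK$, and $\beta^{(2)}_{i}(G;\bK) = 0$
    for all~$i$ and~$\bK$.
  \item No subgroup of finite index in~$G$ maps onto~$\bZ$ with kernel
    of type $\FP_{d}(\bZ)$.
  \end{enumerate}
\end{theoremB}

We do not settle~(I). Our manifolds are not covered by
\textsc{Euclid}ean space, so (II) is not decided here for manifolds that
are, such as hyperbolic ones, nor in dimension~$4$.

\subsection*{Methods and earlier work}

The obstruction in Theorem~A is classical. The manifolds come from
\textsc{Davis}'s reflection construction~\cite{Dav1} applied to a
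non-simply connected homology sphere, and are not simply connected at
infinity. What is new is the choice of triangulation, which makes the
homology vanish. For $n \geq 6$ the chain complex becomes contractible
as soon as finitely many elements $1-g$ are inverted. For $n = 5$ we use
duality in a face ring.

Removing vertices with suspension links is a technique of \textsc{Davis}
and \textsc{Okun}~\cite{DO}. Doubling of vertices is used
in~\cite{ADOS}, and the effect of edge subdivisions on $L^{2}$-homology
is studied in~\cite{AOS2}. The linear algebra
of~\S\ref{sec:five} is that of balanced rigidity~\cite{KNN}. The way
homology of a flag complex enters the homology of its \textsc{Artin}
group goes back to \textsc{Bestvina} and \textsc{Brady}~\cite{BB} and to
\textsc{Davis} and \textsc{Leary}~\cite{DL}; see~\cite{FHL} for
arbitrary fields. Theorem~B combines this with the familiar obstruction
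given by a non-monic \textsc{Alexander} polynomial.

\subsection*{Organisation of the paper}

Part~1 collects the coefficient rings and the facts about reflection
groups that we need. Theorem~A is proved in Part~2, and Theorem~B in
Part~3.

\subsection*{Conventions}

Chain complexes of universal covers consist of right modules, and
coefficient modules are left modules. An \textit{$R$-ring} is a unital
ring homomorphism with source~$R$. Simplicial complexes are finite and
contain the empty simplex; $|\sigma|$ is the number of vertices
of~$\sigma$. A \textit{homology sphere} is a closed PL manifold with the
integral homology of a sphere.

\part{Coefficient rings and reflection groups}

\section{Novikov rings and division rings}

\subsection*{\textsc{Novikov} rings}

For a $\bZ$-graded ring~$R$ we write $R_{*}\nov{t}$ and
$R_{*}\nov{t\inv}$, as in~\cite{Hue}, for the rings of series
$\sum r_{j}t^{j}$ with $r_{j} \in R_{j}$ and with $j$ bounded below and
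above, respectively. If $R = kG$ is graded by~$\chi$ and
$\chi(g) \neq 0$, then $1-g$ is a unit in both rings.

\begin{theorem}[\cite{Ran,HS}]
  \label{thm:fd}
  Let $R$ be strongly $\bZ$-graded. A bounded complex~$C$ of finitely
  generated free $R$-modules is $R_{0}$-finitely dominated if and only
  if $C \otimes_{R} R_{*}\nov{t}$ and $C \otimes_{R} R_{*}\nov{t\inv}$
  are acyclic.
\end{theorem}

The next statement combines the openness of the
\textsc{Bieri}--\textsc{Renz} invariants~\cite{BR} with
\textsc{Sikorav}'s description of them by \textsc{Novikov} homology;
see~\cite{Fis,Kie2}.

\begin{theorem}
  \label{thm:open}
  Let $H$ have a finite classifying space, and let
  $\psi \colon H \to \bZ$ be an epimorphism with kernel of type
  $\FP_{d}(\bZ)$. Let $\chi \colon H \to \bZ$ be any homomorphism. For
  all large integers~$q$, both \textsc{Novikov} rings~$\Lambda$
  of~$\bZ H$ with respect to $q\psi + \chi$ satisfy
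  $H_{i}(H;\Lambda) = 0$ for $i \leq d$.
\end{theorem}

\subsection*{Division rings}

Let $\Gamma$ be a subgroup of a right-angled \textsc{Artin} group, with
a finite classifying space. Then $\Gamma$ is residually torsion-free
nilpotent~\cite{DK}, and has an RFRS subgroup of finite
index~\cite{Ago}. By \textsc{Jaikin-Zapirain}~\cite{Jai}, for every
field~$\bK$ the ring $\bK\Gamma$ embeds in a \textsc{Hughes}-free
division ring $D_{\bK\Gamma}$. This ring is \textit{universal\/}: the
rank of a matrix over $\bK\Gamma$, computed in any division
$\bK\Gamma$-ring, is at most its rank over $D_{\bK\Gamma}$. By
definition,
\begin{displaymath}
  \beta^{(2)}_{i}(\Gamma;\bK)
  = \dim_{D_{\bK\Gamma}} H_{i}(\Gamma; D_{\bK\Gamma}) \ .
\end{displaymath}
On passing to a subgroup of finite index these numbers are multiplied by
the index~\cite{Fis}. Hence all the numbered assertions in Theorems~A
and~B are inherited by subgroups of finite index, and \textit{it
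  suffices to prove the theorems without the word ``RFRS''}.
Universality gives:

\begin{lemma}
  \label{lem:universal}
  If $H_{*}(\Gamma;F) = 0$ for some division $\bK\Gamma$-ring~$F$, then
  $\beta^{(2)}_{i}(\Gamma;\bK) = 0$ for all~$i$.\qed
\end{lemma}

\subsection*{Induced coefficients}

\begin{lemma}
  \label{lem:induced}
  Let $\Gamma$ be a normal subgroup of finite index in a group~$W$, let
  $S$ be a $\bZ\Gamma$-ring, and put $N = \bZ W \otimes_{\bZ\Gamma} S$.
  Let $g \in W$ and $e \geq 1$ satisfy $g^{e} \in \Gamma$. If
  $1 - w\inv g^{e} w$ is a unit in~$S$ for all $w$ in a transversal
  of~$\Gamma$, then $1-g$ acts bijectively on~$N$.
\end{lemma}

\begin{proof}
  We have $N = \bigoplus_{w} w \otimes S$, and $1-g^{e}$ acts on
  $w \otimes S$ as the unit $1 - w\inv g^{e} w$. Now $1-g^{e}$ is the
  product of the commuting elements $1-g$ and $1+g+\dots+g^{e-1}$.
\end{proof}

\section{The Davis complex with coefficients}
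\label{sec:davis}

\subsection*{Colourings}

Let $T$ be a flag complex. Its right-angled \textsc{Coxeter} group~$W$
is generated by the vertices, which have order~$2$ and commute when
adjacent. A simplex~$\sigma$ generates a finite subgroup~$W_{\sigma}$.
The \textsc{Davis} complex~$\Sigma$ is a contractible cube complex with
one $|\sigma|$-cube for each coset of each~$W_{\sigma}$ \cite{Dav2}. We
denote its cellular chain complex by~$C$.

A \textit{colouring} is a map from the vertices of~$T$ onto a set~$J$
which takes different values on adjacent vertices. It defines an
epimorphism $W \to (\bZ/2)^{J}$, whose kernel we call~$\Gamma$. Each
$W_{\sigma}$ injects into $W/\Gamma$, so $\Gamma$ acts freely
on~$\Sigma$, and $C$ is a finite free resolution of~$\bZ$
over~$\bZ\Gamma$. Label each edge of $\Sigma/\Gamma$ by its generator,
and orient it so that the changing coordinate in $(\bZ/2)^{J}$ goes
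from~$0$ to~$1$. This defines a local isometry to the \textsc{Salvetti}
complex of~$T$. Hence $\Gamma$ embeds in a right-angled \textsc{Artin}
group~\cite{HW}.

\subsection*{The complexes $C(T';N)$}

Fix a $\bZ\Gamma$-ring~$S$ and put $N = \bZ W \otimes_{\bZ\Gamma} S$.
For a simplex~$\sigma$ of~$T$ let
\begin{displaymath}
  N_{\sigma} = \Big( \prod_{v \in \sigma} (1-v) \Big) N \subseteq N \ .
\end{displaymath}
For a subcomplex $T' \subseteq T$ let $C(T';N)$ be the chain complex
with $\bigoplus_{\sigma \in T',\, |\sigma| = j} N_{\sigma}$ in
degree~$j$. Its differential is the alternating sum of the inclusions
$N_{\sigma} \subseteq N_{\sigma - v}$, with respect to an ordering of
the vertices.

\begin{lemma}
  \label{lem:model}
  There is an isomorphism $C \otimes_{\bZ\Gamma} S \cong C(T;N)$.
\end{lemma}

\begin{proof}
  The left hand side is $C \otimes_{\bZ W} N$. The complex~$C$ has one
  summand for each simplex $\sigma = \{v_{1}, \dots, v_{j}\}$, induced
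  from the sign representation of~$W_{\sigma}$. Its
  generator~$e_{\sigma}$ has boundary
  $\sum_{i} (-1)^{i} e_{\sigma - v_{i}} (1-v_{i})$. The group
  $W_{\sigma}$ permutes the summands $w \otimes S$ of~$N$ freely, so the
  map $e_{\sigma} \otimes x \mapsto \prod_{v \in \sigma}(1-v)\,x$ is an
  isomorphism from the $\sigma$-summand onto~$N_{\sigma}$. These maps
  commute with the differentials.
\end{proof}

\begin{definition}
  Two distinct non-adjacent vertices $a$ and~$b$ form a \textit{good
    pair} if $1-ab$ acts bijectively on~$N$.
\end{definition}

\begin{lemma}
  \label{lem:split}
  Let $\{a,b\}$ be a good pair, both of whose members lie in the link of
  the simplex~$\sigma$. Then
  $N_{\sigma} = N_{\sigma \cup a} \oplus N_{\sigma \cup b}$.
\end{lemma}

\begin{proof}
  An element $x$ of the intersection satisfies $ax = bx = -x$. Hence
  $(1-ab)x = 0$, and $x=0$. The identity $1-ab = (1-a)b + (1-b)$ shows
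  that $N = (1-a)N + (1-b)N$. Multiply this by
  $\prod_{v \in \sigma}(1-v)$, which commutes with $a$ and~$b$.
\end{proof}

\begin{lemma}
  \label{lem:remove}
  Let $x$ be a vertex of $T' \subseteq T$ whose link in~$T'$ is a
  suspension $\{a,b\} * T''$, with $\{a,b\}$ a good pair. Then the
  inclusion $C(T'-x;N) \to C(T';N)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
  The quotient is the sum of the $N_{\tau \cup x}$ with $\tau$ in the
  link. Filter it by the number of vertices of~$\tau$ in~$T''$. The
  filtration quotients are sums of two-term complexes
  $N_{\sigma \cup a} \oplus N_{\sigma \cup b} \to N_{\sigma}$, which are
  acyclic by Lemma~\ref{lem:split}.
\end{proof}

\section{Reflection manifolds}

\begin{proposition}
  \label{prop:exotic}
  Let $n \geq 5$, and let $T$ be a coloured flag PL triangulation of a
  homology $(n-1)$-sphere with $\pi_{1}(T) \neq 1$. Then $\Gamma$ is the
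  fundamental group of a closed aspherical smooth $n$-manifold. No
  subgroup of finite index in~$\Gamma$ maps onto~$\bZ$ with finitely
  presented kernel.
\end{proposition}

\begin{proof}
  By \textsc{Kervaire}~\cite{Ker}, $T$ bounds a compact contractible PL
  manifold; being contractible, this manifold is smoothable. Reflecting
  it in the dual cells of~$T$ produces a contractible smooth
  $n$-manifold~$\widetilde M$ on which $W$ acts smoothly, properly and
  cocompactly. As $\pi_{1}(T) \neq 1$, the manifold $\widetilde M$ is
  not simply connected at infinity. This is \textsc{Davis}'s
  theorem~\cite{Dav1}, see also \cite[Chapters 9--11]{Dav2}. The
  torsion-free group~$\Gamma$ acts freely on~$\widetilde M$, which
  proves the first claim.

  Suppose that $H = K \rtimes \bZ$ has finite index in~$\Gamma$, with
  $K$ finitely presented. For $j \leq 1$, the $\bZ$-module
  $H^{j}(K;\bZ H)$ is induced from the trivial subgroup of~$\bZ$, with
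  coefficient group $H^{j}(K;\bZ K)$. The \textsc{Wang} sequence
  therefore embeds $H^{j}(K;\bZ K)$ in
  $H^{j+1}(H;\bZ H) = H^{j+1}_{c}(\widetilde M) = 0$. So $K$ has exactly
  one end. An extension of two infinite finitely presented groups is
  simply connected at infinity if one of them has one end
  (\textsc{Jackson}~\cite{Jac}). Since $H$ acts freely and cocompactly
  on~$\widetilde M$, this is a contradiction.
\end{proof}

\part{Manifolds that do not virtually fibre}

\section{A flag homology sphere}
\label{sec:sphere}

Let $P$ be the \textsc{Poincar\'e} homology $3$-sphere, and let
$L \subset P$ be a $2$-dimensional spine of the complement of a ball.
Then $L$ is acyclic and $\pi_{1}(L) \neq 1$. We triangulate~$P$ so that
$L$ is a full subcomplex. Fix $m \geq 2$, and consider three posets:
\begin{itemize}
\item $\cL$ consists of the non-empty simplices of~$L$;
\item $\cB$ consists of the simplices of~$P$ which meet~$L$ but do not
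  lie in~$L$;
\item $\cS = \{0, \dots, m\} \times \{+,-\}$, where
  $(i,\epsilon) < (i',\epsilon')$ if and only if $i < i'$.
\end{itemize}
The set $\cL \cup \cB$ is ordered by inclusion, and we write $X$ for its
order complex. No element of~$\cB$ lies below an element of~$\cL$. The
order complex of~$\cS$ is the boundary of the cross-polytope
in~$\bR^{m+1}$.

\begin{definition}
  Let $\cQ = (\cL \times \cS) \sqcup \cB$. We give $\cL \times \cS$ the
  product order, retain the order of~$\cB$, and declare
  $(v,i,\epsilon) < b$ if $v < b$. Let $T$ be the order complex
  of~$\cQ$.
\end{definition}

As an order complex, $T$ is flag.

\begin{lemma}
  \label{lem:sphere}
  The complex~$T$ is a PL triangulation of a homology $(m+3)$-sphere,
  and $\pi_{1}(T) \cong \pi_{1}(L)$.
\end{lemma}

\begin{proof}
  Let $h \colon P \to [0,1]$ be the simplicial map with
  $h\inv(0) = L$. Let $D \subset \bR^{m+1}$ be the unit ball of
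  $\|\cdot\|_{1}$, triangulated as the cone on its boundary. Triangulate
  $P \times D$ without adding vertices. The function
  $f(x,y) = h(x) + \|y\|_{1}$ is linear on simplices, has zero set
  $L \times 0$, and is at least~$1$ on all other vertices. Hence
  $f\inv[0,\frac12]$ is a regular neighbourhood of $L \times 0$
  \cite[Chapter~3]{RS}. It is a compact acyclic PL manifold of
  dimension~$m+4$, with a spine of codimension at least~$4$. So its
  boundary $f\inv(\frac12)$ is a homology sphere with fundamental
  group~$\pi_{1}(L)$. We show that $T$ is a linear triangulation
  of~$f\inv(\frac12)$.

  Choose a point in the interior of each simplex in $\cL \cup \cB$,
  taking it on the level $h = \frac12$ for the simplices in~$\cB$. These
  points realise $X$ as a linear triangulation of $h\inv[0,\frac12]$. A
  simplex of~$X$ is a join $\lambda * \beta$ of chains in $\cL$
  and~$\cB$. On it $h$ is affine, with value~$0$ on~$\lambda$ and
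  value~$\frac12$ on~$\beta$. The part of $f\inv(\frac12)$ lying over
  this simplex is therefore the join
  \begin{displaymath}
    \big( \lambda \times \tfrac12 \partial D \big) * (\beta \times 0) \ .
  \end{displaymath}
  The product $\lambda \times \frac12 \partial D$ is linearly
  triangulated by the chains of $\lambda \times \cS$, compatibly with
  faces of~$\lambda$. The resulting simplices are exactly the chains
  of~$\cQ$.
\end{proof}

\section{Contractibility after localisation}

We keep the complex~$T$ of~\S\ref{sec:sphere} and give every vertex its
own colour, so that $\Gamma$ is the commutator subgroup of~$W$. For
$v \in \cL$ and $0 \leq i \leq m$, the vertices $(v,i,+)$ and $(v,i,-)$
are not adjacent; let $g_{v,i} \in W$ be their product. We define the
finite set
\begin{displaymath}
  \Phi = \big\{ w\inv g_{v,i}^{2}\, w \ \big|\ v \in \cL,\
  0 \leq i \leq m,\ w \text{ in a fixed transversal of } \Gamma \big\}
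  \subset \Gamma \ .
\end{displaymath}

\begin{theorem}
  \label{thm:local}
  Let $S$ be a $\bZ\Gamma$-ring in which $1-g$ is a unit for every
  $g \in \Phi$; for example, the non-commutative localisation
  of~$\bZ\Gamma$ at these elements. Then $C \otimes_{\bZ\Gamma} S$ is
  contractible.
\end{theorem}

\begin{proof}
  The complex is bounded and free, so by Lemma~\ref{lem:model} it
  suffices to show that $C(T;N)$ is acyclic. All the pairs $(v,i,\pm)$
  are good, by Lemma~\ref{lem:induced}. We first use
  Lemma~\ref{lem:remove} to delete every vertex $(v,i,\epsilon)$ with
  $i \neq \dim v$. In an order complex, the link of a vertex is a
  suspension on a given incomparable pair in that link if all its other
  vertices are comparable with both members of the pair.

  \medbreak

  \textit{Step 1: the vertices with $i > \dim v$.} We treat the
  simplices~$v$ in order of increasing dimension, and for each~$v$ we
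  delete these vertices in order of decreasing~$i$. Consider the moment
  when $x = (v,i,\epsilon)$ is deleted. The pair $(v,i-1,\pm)$ is still
  present and lies below~$x$. Everything above~$x$ lies above both its
  members. Let $(w,j,\epsilon')$ be any other remaining vertex
  below~$x$. If $w = v$, then $j \leq i-2$. If $w < v$, then $w$ has
  already been treated, so $j \leq \dim w \leq \dim v - 1 \leq i-2$. In
  both cases the vertex lies below both members of the pair. So
  Lemma~\ref{lem:remove} applies.

  \medbreak

  \textit{Step 2: the vertices with $i < \dim v$.} We treat the
  simplices~$v$ in order of decreasing dimension, and for each~$v$ we
  delete these vertices in order of increasing~$i$. When
  $x = (v,i,\epsilon)$ is deleted, the pair $(v,i+1,\pm)$ is present,
  since $i+1 \leq \dim v \leq 2 \leq m$. Everything below~$x$ lies below
  both its members, and every $b \in \cB$ above~$x$ lies above both. Let
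  $(w,j,\epsilon')$ be any other remaining vertex above~$x$. If $w = v$,
  then $j \geq i+2$. If $w > v$, then $j = \dim w \geq i+2$. Again
  Lemma~\ref{lem:remove} applies.

  \medbreak

  \textit{Step 3: what remains.} The remaining complex~$T_{1}$ has the
  vertices $v^{\pm} = (v, \dim v, \pm)$ for $v \in \cL$, and the
  vertices $b \in \cB$. We have $v^{\epsilon} < w^{\epsilon'}$ if and
  only if $v < w$. So a simplex of~$T_{1}$ is a simplex
  $\lambda * \beta$ of~$X$ together with a choice~$\epsilon$ of a sign
  for each vertex of~$\lambda$. Applying Lemma~\ref{lem:split} once for
  each vertex of~$\lambda$ gives
  \begin{displaymath}
    \bigoplus_{\epsilon} N_{\lambda^{\epsilon} \cup \beta}
    = N_{\beta} \ .
  \end{displaymath}
  Order the vertices of~$T_{1}$ compatibly with an ordering of those
  of~$X$. Then summation identifies $C(T_{1};N)$ with the complex
  $\bigoplus_{\lambda * \beta \in X} N_{\beta}$, whose differential is
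  again the alternating sum of inclusions.

  Filter this complex by~$|\beta|$. Each filtration quotient is a sum,
  over chains $\beta \subseteq \cB$, of shifted augmented chain
  complexes of
  \begin{displaymath}
    L_{\beta} = \{ \lambda \subseteq \cL \mid \lambda * \beta \in X \}
  \end{displaymath}
  with constant coefficients~$N_{\beta}$. If $\beta$ is empty,
  $L_{\beta}$ is the barycentric subdivision of~$L$, which is acyclic.
  Otherwise let $b$ be the least element of~$\beta$. As $L$ is full,
  $b \cap L$ is a non-empty simplex, and $L_{\beta}$ is its barycentric
  subdivision. Hence all the filtration quotients are acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~A for $n \geq 6$]
  Take $m = n-4$. By Lemma~\ref{lem:sphere} and
  Proposition~\ref{prop:exotic}, $\Gamma$ is the fundamental group of a
  closed aspherical smooth $n$-manifold, and (2) holds.

  The retraction of~$W$ onto the infinite dihedral group generated by
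  $(v,i,\pm)$ maps $\Gamma$ onto the infinite cyclic group
  $\langle g_{v,i}^{2} \rangle$. It sends every conjugate
  of~$g_{v,i}^{2}$ to~$g_{v,i}^{\pm 2}$. So each $g \in \Phi$ is
  non-zero in $H_{1}(\Gamma;\mathbb{Q})$. In particular $g \neq 1$, and
  Theorem~\ref{thm:local} applies to $S = D_{\bK\Gamma}$. This
  proves~(1).

  Since $\Phi$ is finite, there is an epimorphism
  $\chi \colon \Gamma \to \bZ$ which is non-zero on every element
  of~$\Phi$. Let $K$ be its kernel. Theorem~\ref{thm:local} applies to
  both \textsc{Novikov} rings of~$\bZ\Gamma$, so $C$ is
  $\bZ K$-finitely dominated by Theorem~\ref{thm:fd}. Thus $K$ is of
  type $\FP(\bZ)$. A normal subgroup of type $\FP(\bZ)$ with infinite
  cyclic quotient in an $n$-dimensional \textsc{Poincar\'e} duality
  group is a \textsc{Poincar\'e} duality group of dimension~$n-1$
  \cite[\S9]{Bie}. This proves~(3).
\end{proof}

\section{Dimension five}
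\label{sec:five}

Step~2 above needs $m \geq 2$. In dimension~$5$ we use a different
triangulation, which exists for every homology sphere of even dimension.

\begin{theorem}
  \label{thm:even}
  Every triangulated homology sphere of dimension $2k \geq 2$ has a
  coloured flag subdivision~$T$ such that
  $\beta^{(2)}_{i}(\Gamma;\bK) = 0$ for all~$i$ and all fields~$\bK$.
\end{theorem}

\subsection*{The subdivision}

Let $B_{0}$ be the barycentric subdivision. It is flag, and its vertices
have \textit{types} $0, \dots, 2k$, each occurring once in each facet.
Put $c_{0} = 0$. For $i = 1, \dots, k$ in turn, subdivide stellarly all
triangles whose vertices have the types $c_{i-1}$, $2i-1$ and~$2i$, and
give the new vertices a new type~$c_{i}$. A simplex contains at most one
such triangle, so the order within a step does not matter. Call the
result~$B$.

A vertex of~$B$ receives \textit{colour}~$i$ if its type is $c_{i-1}$,
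$2i-1$ or~$2i$, where $1 \leq i \leq k$. It receives colour~$0$ if its
type is~$c_{k}$. By induction on the steps, each facet of~$B_{0}$ has
been subdivided as
\begin{equation}
  \label{eq:join}
  c * \partial\Delta_{1} * \dots * \partial\Delta_{k} \ ,
\end{equation}
where $c$ is an interior vertex of colour~$0$, and $\Delta_{i}$ is a
triangle with one vertex of each of the three types of colour~$i$. In
particular, each facet of~$B$ has one vertex of colour~$0$ and two
vertices of every other colour.

Let $T$ be obtained from~$B$ by bisecting every edge whose ends have the
same colour~$i$, and give the midpoint a new colour~$i'$. This replaces
each $\partial\Delta_{i}$ in~\eqref{eq:join} by a hexagon, and we obtain
a colouring of~$T$ with $2k+1$ colours. The complex~$T$ is flag. Indeed,
pairwise adjacent vertices lie in a common facet of the flag
complex~$B_{0}$, and the subdivision of that facet is a full subcomplex
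of~$T$ and a join of flag complexes.

\subsection*{A local system}

Let $F = \bK(\alpha)$ be the rational function field. We assign a number
$x_{v} \in F^{\times}$ to each vertex~$v$ of~$T$. The three types of
colour $i \in \{1, \dots, k\}$ receive the values $1$, $\alpha$
and~$\alpha^{2}$, and midpoints receive the value~$1$. The values on
colour~$0$ will be chosen later.

Let $N$ be the tensor product of $2k+1$ copies of~$F^{2}$, one for each
colour. We let $v$ act on the factor of its colour by the involution
\begin{displaymath}
  \begin{pmatrix} 0 & -x_{v}\inv \\ -x_{v} & 0 \end{pmatrix} .
\end{displaymath}
This defines an action of~$W$ in which $W/\Gamma$ permutes the
coordinate lines simply transitively. Hence
$N = \bZ W \otimes_{\bZ\Gamma} F$ for a character
$\Gamma \to F^{\times}$. The image of $1-v$ on~$F^{2}$ is the line
spanned by $(1,x_{v})$. Two vertices $a$ and~$b$ of the same colour form
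a good pair if $x_{a} \neq x_{b}$.

\begin{proof}[Proof of Theorem~\ref{thm:even}]
  By Lemmas~\ref{lem:universal} and~\ref{lem:model}, it suffices to
  choose the remaining values so that $C(T;N)$ is acyclic.

  The link of the midpoint of an edge~$ab$ is a suspension on the good
  pair $\{a,b\}$, and stays so when other midpoints are deleted. By
  Lemma~\ref{lem:remove} we may therefore replace $T$ by the
  complex~$T_{0}$ of those simplices of~$B$ which have at most one
  vertex of each colour. The complex $C(T_{0};N)$ is a sum of copies of
  the complex~$C'$ formed in the same way from the tensor factors
  $0, \dots, k$ alone.

  Let $F[B]$ be the face ring of~$B$, with variables~$y_{v}$, graded
  by~$\bZ^{k+1}$ according to colour. For $0 \leq i \leq k$ put
  \begin{displaymath}
    \theta_{i} = \sum_{v \text{ of colour } i} y_{v}
    \qquad \text{and} \qquad
    \theta_{i}' = \sum_{v \text{ of colour } i} x_{v} y_{v} \ .
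  \end{displaymath}
  Consider the part of degree $\mathbf{1} = (1, \dots, 1)$ of the
  \textsc{Koszul} complex of these $2k+2$ elements. It has a basis
  consisting of the monomials~$y_{\sigma}$ for $\sigma \in T_{0}$,
  multiplied by one of the two exterior generators for each colour
  missing from~$\sigma$. The differential replaces such a generator by
  $\theta_{i}$ or~$\theta_{i}'$. Up to signs of basis elements, this is
  the dual of~$C'$.

  The $2k+1$ forms other than~$\theta_{0}'$ restrict to a basis of the
  linear forms on each facet of~$B$, so they are a system of parameters.
  As $B$ is a homology sphere, $F[B]$ is \textsc{Gorenstein}. Hence
  these forms are a regular sequence, and the quotient~$A$ by them is a
  \textsc{Poincar\'e} duality algebra whose socle is spanned by the
  monomial of any facet \cite[II.5 and III.2]{Sta}. Fix an isomorphism
  $\deg \colon A_{(1,2,\dots,2)} \to F$, and put
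  $U = A_{(0,1,\dots,1)}$. Then $A_{\mathbf{1}}$ is dual to~$U$. By
  regularity, $C'$ is acyclic if and only if multiplication
  $\theta_{0}' \colon U \to A_{\mathbf{1}}$ is bijective. This happens
  if and only if the bilinear form
  \begin{displaymath}
    \sum_{c \text{ of colour } 0} x_{c}\, q_{c} \ , \qquad
    q_{c}(u,u') = \deg(y_{c} u u') \ ,
  \end{displaymath}
  is non-degenerate on~$U$. Neither $U$ nor the~$q_{c}$ depend on the
  values~$x_{c}$ still to be chosen.

  By~\eqref{eq:join}, multiplication by~$y_{c}$ annihilates all but
  three variables of each colour $i \geq 1$. Modulo $\theta_{i}$
  and~$\theta_{i}'$, these three span a line. Hence
  $\dim y_{c}U \leq 1$, and the symmetric form~$q_{c}$ has rank at
  most~$1$. Write each non-zero~$q_{c}$ as
  $a_{c}\, \phi_{c} \otimes \phi_{c}$, with $a_{c} \in F^{\times}$ and
  $\phi_{c} \in U^{*}$. The spaces $y_{c}U$ span~$A_{\mathbf{1}}$, so by
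  duality the~$q_{c}$ have no common radical. Thus the~$\phi_{c}$
  span~$U^{*}$, and we can choose a basis $(\phi_{c})_{c \in I}$ among
  them.

  Put $x_{c} = \alpha$ for $c \in I$, and $x_{c} = 1$ otherwise. Since
  $\theta_{0} = 0$ in~$A$, we have $\sum_{c} q_{c} = 0$. Therefore
  \begin{displaymath}
    \sum_{c} x_{c}\, q_{c}
    = (\alpha - 1) \sum_{c \in I} a_{c}\, \phi_{c} \otimes \phi_{c} \ ,
  \end{displaymath}
  which is non-degenerate.
\end{proof}

\begin{proof}[Proof of Theorem~A for $n = 5$]
  Let $P^{\circ}$ be the complement of an open ball in the
  \textsc{Poincar\'e} sphere. Then
  \begin{displaymath}
    \partial(P^{\circ} \times D^{2})
    = (P^{\circ} \times S^{1}) \cup (S^{2} \times D^{2})
  \end{displaymath}
  is a homology $4$-sphere with fundamental group $\pi_{1}(P) \neq 1$.
  Triangulate it as in Theorem~\ref{thm:even}, and apply
  Proposition~\ref{prop:exotic}.
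\end{proof}

\part{Finite domination over fields and over the integers}

\section{A non-monic obstruction in all finite covers}

\subsection*{The group}

Fix $d \geq 2$, and let $Q$ and~$Q'$ be two oriented $(d-1)$-spheres.
Let $L_{1}$ be the union of the mapping cylinders of simplicial maps
$Q \to S^{d-1} \leftarrow Q'$ of degrees $2$ and~$3$, respectively. Let
$L_{2}$ be a cylinder $S^{d-1} \times [0,1]$ whose ends are $Q$
and~$Q'$, with homologous orientations. We triangulate
$L_{1} \cup L_{2}$ so that all these spaces are subcomplexes, and pass
to the barycentric subdivision. Then they are full subcomplexes of a
flag complex.

Write $\Sal(-)$ for the \textsc{Salvetti} complex of a flag complex. Let
$Y$ be obtained from $\Sal(L_{1}) \sqcup \Sal(L_{2})$ by joining the two
pieces with the cylinders $\Sal(Q) \times [0,1]$ and
$\Sal(Q') \times [0,1]$. This is a finite cube complex of
dimension~$d+1$. Let $\hat L$ be the flag complex obtained from
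$L_{1} \cup L_{2}$ by attaching cones on $Q$ and on~$Q'$. There is a map
$Y \to \Sal(\hat L)$ which sends the two intervals $[0,1]$ to the loops
of the two cone points. It embeds each of the two vertex links as a full
subcomplex, so it is a local isometry. Hence $Y$ is aspherical, and
$G = \pi_{1}(Y)$ embeds in a right-angled \textsc{Artin}
group~\cite{HW}.

The group~$G$ is generated by the \textsc{Artin} groups of $L_{1}$
and~$L_{2}$, whose generators we write as $v_{1}$ and~$v_{2}$, and by a
stable letter~$z$. The additional relations are
\begin{displaymath}
  v_{2} = v_{1} \quad (v \in Q) \ , \qquad
  v_{2} = z v_{1} z\inv \quad (v \in Q') \ .
\end{displaymath}
Let $\chi \colon G \to \bZ$ send all these generators to~$1$.

\begin{lemma}
  \label{lem:alexander}
  Let $N$ be a $\bZ G$-module on which $1-v$ acts bijectively for every
  \textsc{Artin} generator~$v$. Then $H_{d+1}(G;N)$ and $H_{d}(G;N)$ are
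  the kernel and the cokernel of $3-2z \colon N \to N$, and all other
  homology vanishes.
\end{lemma}

\begin{proof}
  Let $L'$ be one of $L_{1}$, $L_{2}$, $Q$ and~$Q'$. The map
  $e_{\sigma} \otimes x \mapsto \sigma \otimes \prod_{v \in
    \sigma}(1-v)\,x$ is an isomorphism from the chain complex of
  $\Sal(L')$ with coefficients in~$N$ to the augmented simplicial chain
  complex of~$L'$ with constant coefficients~$N$, with $\sigma$ placed
  in degree~$|\sigma|$. As $L' \simeq S^{d-1}$, the homology is one copy
  of~$N$, in degree~$d$.

  These isomorphisms commute with inclusions of subcomplexes. They also
  commute with multiplication by~$z$, since
  $(1-v_{2})z = z(1-v_{1})$ for $v \in Q'$. The
  \textsc{Mayer}--\textsc{Vietoris} sequence of~$Y$ thus shows that
  $H_{*}(G;N)$ is the homology of the two-term complex
  \begin{displaymath}
    N \oplus N \longrightarrow N \oplus N \ , \qquad
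    (x,y) \mapsto (2x + 3y,\ x + zy) \ ,
  \end{displaymath}
  in degrees $d+1$ and~$d$. Eliminating~$x$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~B]
  (1) Let $\bK$ be a field. The element $3-2z$ of $\bK G$ is non-zero,
  and its homogeneous components with respect to~$\chi$ are zero or
  units. It is therefore invertible in $D_{\bK G}$ and in both
  \textsc{Novikov} rings of~$\bK G$. The same is true of the elements
  $1-v$. By Lemma~\ref{lem:alexander}, the homology of~$G$ vanishes with
  coefficients in each of these three rings. So
  $\beta^{(2)}_{i}(G;\bK) = 0$ for all~$i$, and $\ker\chi$ is of type
  $\FP(\bK)$ by Theorem~\ref{thm:fd}.

  \medbreak

  (2) Suppose that $H$ has finite index~$e$ in~$G$, and that
  $\psi \colon H \to \bZ$ is an epimorphism with kernel of type
  $\FP_{d}(\bZ)$. Passing to a subgroup, we may assume that $H$ is
  normal. Let $r$ be the order of~$z$ in~$G/H$. Consider the
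  element~$z^{r}$ and the elements $w\inv v^{e} w$, where $v$ is an
  \textsc{Artin} generator and $w$ runs through a transversal of~$H$.
  These are finitely many elements of~$H$, and $\chi$ is non-zero on all
  of them. Hence so is $\psi' = q\psi + \chi|_{H}$ for large~$q$.

  Let $\Lambda$ be the \textsc{Novikov} ring of~$\bZ H$ whose series
  have $\psi'$-degree bounded below, and put
  $N = \bZ G \otimes_{\bZ H} \Lambda$. For large~$q$,
  Theorem~\ref{thm:open} gives $H_{d}(G;N) = H_{d}(H;\Lambda) = 0$. By
  Lemmas~\ref{lem:induced} and~\ref{lem:alexander}, the element $3-2z$
  acts surjectively on~$N$. It then acts surjectively on
  $N_{0} = \bigoplus_{i=0}^{r-1} z^{i} \otimes \Lambda$, which is a
  direct summand of~$N$ as a $\langle z \rangle$-module. The map
  \begin{displaymath}
    p \colon N_{0} \to \Lambda \ , \qquad
    z^{i} \otimes y \mapsto 3^{i}\, 2^{r-1-i}\, y \ ,
  \end{displaymath}
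  is onto, because $2^{r-1}$ and~$3^{r-1}$ are coprime. It sends
  $(3-2z)(z^{i} \otimes y)$ to~$0$ for $i < r-1$, and to
  $(3^{r} - 2^{r}z^{r})\,y$ for $i = r-1$. Consequently
  $(3^{r} - 2^{r}z^{r})\,y = 1$ for some $y \in \Lambda$.

  Let $y_{0} \in \bZ H$ be the non-zero homogeneous component of~$y$ of
  lowest degree. The lowest component of the product is $3^{r}y_{0}$ if
  $\psi'(z^{r}) > 0$, and $-2^{r}z^{r}y_{0}$ if $\psi'(z^{r}) < 0$.
  Neither is equal to~$1$. This contradiction proves~(2).
\end{proof}

\end{document}
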